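\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sn}{\mathsf n}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tp}{\widetilde\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
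\newcommand{\lsm}{\lesssim}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Modified wave operators without analyticity]{Modified wave operators without analyticity, and failure of uniqueness, for focusing long range Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the final-state problem for the focusing equation $i\pd_tu+\frac12\Delta u=-|u|^pu$ in every dimension and for all $0<p<2/d$, with smooth final data of arbitrary size. Neither analyticity nor Gevrey regularity is assumed, and the data may have compact support. The linearized problem is ill-posed in this class, and the previous construction required small, nonvanishing, analytic data.

We also prove that uniqueness fails. For every such datum and every $N$, a continuum of solutions agree with the same asymptotic profile up to $O(t^{-N})$. This happens even for small analytic data.

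The proof uses high-frequency waves which enter the region of modulational instability along its stable direction. They disappear from the final state, and their quadratic interactions cancel the obstruction to solving the equation from infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main theorem}

Fix $d\ge1$. This paper concerns the equation
\begin{equation}\label{eq:nls}
i\pd_tu+\tfrac12\Delta u=\lambda|u|^pu,\qquad x\in\R^d,\qquad 0<p<\tfrac2d .
\end{equation}
We put $\al=dp/2\in(0,1)$. For $p\le2/d$ nontrivial solutions are not asymptotically free \cite{Strauss,Barab}, so the free wave must be replaced by a profile with a nonlinear phase. The final-state problem then has two parts:
\begin{itemize}
\item (Existence) Does some solution approach the profile attached to a given final datum $W$?
\item (Uniqueness) Does the profile determine that solution?
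\end{itemize}

At the critical power $p=2/d$, modified wave operators for small data were obtained by Ozawa \cite{Ozawa} and Ginibre-Ozawa \cite{GO}, and the small-data Cauchy problem was treated by Hayashi-Naumkin \cite{HN}. See \cite{SW2} for recent work on large final states. The small-data theory needs only finitely many derivatives and does not see the sign of $\lambda$.

Below the critical power, Hayashi-Kaikina-Naumkin \cite{HKN} found the asymptotics of a class of analytic solutions on the line, and raised the question of constructing modified wave operators. Shen-Wu \cite{SW} constructed them for all $d$ and all $0<p<2/d$, by an argument valid for either sign, when $W$ is small, nonvanishing and analytic. They also identified the higher-order profiles required for $p\le1/d$, building on the work of Ginibre-Velo \cite{GV} on the Hartree equation, and proved uniqueness in analytic classes. Kawamoto-Mizutani \cite{KM} removed smallness, nonvanishing and analyticity for $d=1$, $4/\sqrt7<p<2$ and $\lambda>0$. They obtain uniqueness from a polynomial rate of convergence. Their proof uses a modified energy which is positive because the equation is defocusing.

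For $\lambda<0$ there is a strong reason to expect that something close to analyticity is necessary. Write $u=(it)^{-d/2}e^{i|x|^2/2t}a(t,x/t)$ and linearize around an $a$ of constant modulus $|W|$. A perturbation with wave number $k$ has the squared frequency
\[
\frac{|k|^2}{2t^2}\Big(\frac{|k|^2}{2t^2}+\lambda p\,t^{-\al}|W|^p\Big).
\]
If $\lambda<0$, every mode eventually becomes unstable, with a total amplification of order $\exp(c|k|^{(2-2\al)/(2-\al)})$. The linearized final-state problem is therefore ill-posed in Sobolev spaces and in $C^\infty$. The underlying Euler system is elliptic. For that system, analyticity is known to be necessary for the Cauchy problem \cite{Met}.

We show that \eqref{eq:nls} itself behaves differently. Smooth final data are attained, by a nonlinear mechanism, and the same mechanism destroys uniqueness.

\subsection{Main results}
We normalize $\lambda=-1$ and write $J=x+it\nabla$.

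\begin{defn}[Admissible final data]\label{def:adm}
Let $W=|W|e^{i\Theta}\not\equiv0$, where $|W|$ is smooth and bounded, $\Theta$ is real, and $\nabla\Theta$ is bounded with all its derivatives. We call $W$ admissible if one of the following holds.
\begin{enumerate}
\item[(a)] $W\in L^2$, and $|\nabla^n|W||\lsm_n|W|$ for all $n$.
\item[(b)] $W\in L^{q}$ for some $q<2$, and $|\nabla^n|W||\lsm_{n,\epsilon}|W|^{1-\epsilon}$ for all $n$ and all $0<\epsilon<1$.
\end{enumerate}
\end{defn}

Class (a) consists of the functions $e^\Psi\in L^2$ with $\nabla\Psi\in C_b^\infty$, and so contains all the data of \cite{SW}. Class (b) contains Gaussians and the usual compactly supported bump functions. Both classes are invariant under multiplication by $e^h$ with $h\in C_b^\infty$.

Let $u^{(\mu)}$ be the Fuchsian profile of order $\mu$ associated with $W$. It is the explicit finite expansion introduced in \cite{SW}, and is recalled in Section \ref{ss:profile}.

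\begin{thm}[Existence and non-uniqueness]\label{thm:main}
Let $d\ge1$, $0<p<2/d$ and $\lambda=-1$. Let $W$ be admissible and let $N>0$. For every sufficiently large integer $\mu$, there is a continuum of distinct global solutions of \eqref{eq:nls}, with $u,Ju\in C(\R;L^2)$, such that
\begin{equation}\label{eq:main}
\|u(t)-u^{(\mu)}(t)\|_{L^2}+\|J(u-u^{(\mu)})(t)\|_{L^2}=O(t^{-N}),\qquad t\to\infty .
\end{equation}
If $1/d<p<2/d$, each of them satisfies
\begin{equation}\label{eq:ode}
\Big\|u(t)-\frac{e^{i|x|^2/2t}}{(it)^{d/2}}\,W\Big(\frac xt\Big)\exp\Big[\frac{i\,t^{1-\al}}{1-\al}\Big|W\Big(\frac xt\Big)\Big|^p\Big]\Big\|_{L^2}\longrightarrow0 .
\end{equation}
\end{thm}

\begin{remark}[Modified wave operators]
The relation $W\mapsto u(0)$ is thus defined on all admissible data, and it is multivalued at each of them. In particular, for $\lambda<0$ the analytic uniqueness class of \cite{SW} cannot be replaced by any rate of the form \eqref{eq:main}.

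When $d=1$, \eqref{eq:main} also gives $\|u-u^{(\mu)}\|_{L^\infty}=O(t^{-N-1/2})$ and $\|u\|_{L^\infty}\lsm t^{-1/2}$. Nothing similar can occur for $p\ge2/d$. There Gronwall's inequality shows that two solutions bounded by $C_0t^{-d/2}$ coincide if their distance in $L^2$ is $O(t^{-N})$ with $N>N(C_0)$.
\end{remark}

\begin{remark}[Scope]
Zeros of finite order are excluded by Definition \ref{def:adm}. For $d\ge2$ we do not claim the $L^\infty$ asymptotics which \cite{SW} gives for analytic data.
\end{remark}

\subsection{Main ideas}
We work with $s=1/t$ and look for a perturbation of the profile of size roughly $s^{M/2}$, where $M$ is large.
\begin{itemize}
\item \emph{(The obstruction lies at low frequencies).} The linearized energy is indefinite, but it is monotone after multiplication by $s$. It is the focusing counterpart of the energy in \cite{KM}. Together with a virial identity, it shows that solutions of the adjoint equation are essentially smooth at the acoustic scale $(s^\al|W|^p)^{1/2}$. By the duality argument of local solvability theory \cite{Hor}, every source that oscillates faster can be removed with polynomial loss.

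\item \emph{(Absorbed waves).} A wave of high frequency oscillates until its mode becomes unstable. If it is a recessive Airy solution at this turning point, it decays faster than any power afterwards. We build such waves by the uniform method of Langer and Ludwig \cite{Ludwig,Olver}.

\item \emph{(Quadratic control).} Two absorbed waves with nearby frequencies produce a slowly varying source. Its pairing with the dangerous adjoint mode does not vanish. Hence any source of size $s^M$ can be imitated, modulo removable ones, by waves of size about $s^{M/2}$.

\item \emph{(Free signs).} The source is quadratic in the waves, so each packet may be given either sign. This produces a continuum of solutions.
\end{itemize}
Cancelling an error by the square of an oscillation goes back to Nash \cite{Nash}; see \cite{DS} for fluid equations. The use of nonlinear terms to reach directions missed by a linearized control problem appears in \cite{CC}. What is particular here is that the instability which causes the obstruction also erases the oscillations.

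\section{Preliminaries}

\subsection{Notation and parameters}
We identify $\zeta=\zeta_1+i\zeta_2$ with $(\zeta_1,\zeta_2)\in\R^2$ and write $\langle F,\vp\rangle=\iint(F_1\vp_1+F_2\vp_2)\,ds\,dy$. We fix a radial $\beta\in C_c^\infty(\{|\xi|<2\})$ which equals one for $|\xi|\le1$.

The parameters are chosen in the following order. First $\kappa>0$ is small, depending on $d$ and $p$. Then $M$ is large, and
\[
M'=\Big(1+\frac\kappa4\Big)\frac M2,\qquad \delta=M^{-2},\qquad \nu=\frac{\al(1-\al)\delta}4 .
\]
Then $\mu$ is large. Finally $s_0$ is a small dyadic number. For $0<\tau\le s_0$ we put
\begin{equation}\label{eq:scales}
R=\tau^{-\kappa},\qquad \ell=\tau^{-\sqrt\kappa},\qquad \ep=\tau^{\al/4}.
\end{equation}
An \emph{exponent} denoted by $C$ depends only on $d$ and $p$. Thus $R^C\ll\ell$, $\ell^C\ll\ep^{-1}$ and $\kappa M\gg C$. Implicit \emph{constants} may depend on $W,\kappa,M,\mu$, but not on $\tau$ or $s_0$. The letter $\epsilon$ denotes an arbitrarily small positive number. The symbol $O(\tau^\infty)$ means $O(\tau^n)$ with $n$ as large as needed. Every approximation scheme below is stopped after the finitely many steps required for this.

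\subsection{The Fuchsian profile}\label{ss:profile}
The function $u=(it)^{-d/2}e^{i|x|^2/2t}a(t,x/t)$ solves \eqref{eq:nls} if and only if $\psi(s,y)=\overline{a(1/s,y)}$ solves
\begin{equation}\label{eq:psi}
i\pd_s\psi+\tfrac12\Delta\psi+g|\psi|^p\psi=0,\qquad g(s)=s^{\al-2}.
\end{equation}
Moreover $\|u\|_{L^2}=\|\psi\|_{L^2}$ and $\|Ju\|_{L^2}=\|\nabla\psi\|_{L^2}$.

We recall the recursion of \cite[Section 4]{SW}, with the sign adapted to $\lambda=-1$. Let $r=t^{-\al}$ and $\gamma=(1-\al)/\al$. For $a=\exp(L-it^{1-\al}S)$ with $S$ real, the equation is satisfied if
\begin{align*}
\al r\pd_rS&=(1-\al)S-\tfrac r2|\nabla S|^2+e^{p\re L},\\
\al\pd_rL&=-\nabla S\cdot\nabla L-\tfrac12\Delta S-\tfrac i2r^\gamma(\Delta L+\nabla L\cdot\nabla L).
\end{align*}
On $\{W\ne0\}$ let $\Psi=\log|W|+i\Theta$. There is a formal solution
\[
L=\Psi+\sum_jr^j\Omega_j(\log r,y),\qquad S=-\frac{|W|^p}{1-\al}+\sum_jr^j\Sigma_j(\log r,y),
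\]
where $j\in1+\mathbb N_0+\gamma\mathbb N_0$ and $\Omega_j,\Sigma_j$ are polynomials in $\log r$. Indeed, at order $j$ the system prescribes first $(j+\pd_{\log r})\Omega_j$ and then $(j-\gamma+\pd_{\log r})\Sigma_j$. If $j=\gamma$, the free constant is set to zero.

By induction, all coefficients are polynomials in $|W|^p$ and in derivatives of $\Psi,\overline\Psi$ of positive order, and those of $S$ are divisible by $|W|^p$. The monomials of $L-\Psi$ that do not contain $|W|^p$ are those of the free equation, and carry positive integer powers of $1/t$.

Let $L^{(\mu)},S^{(\mu)}$ be the truncations to $j<\mu$. We define $u^{(\mu)}$ by
\[
a^{(\mu)}=W\exp\big[\chi_\mu\,(L^{(\mu)}-\Psi-it^{1-\al}S^{(\mu)})\big].
\]
Here $\chi_\mu=1$ in case (a), and $\chi_\mu=1-\beta(t^\mu|W|)$ in case (b), with $\beta$ viewed as a function of the radius.

\subsection{The equation for the perturbation}
Write $\overline{a^{(\mu)}(1/s,y)}=Be^{i\phi}$, with $B\ge0$ and $\phi$ the smooth phase given by the last formula. Set
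\[
v=\nabla\phi,\qquad G=pgB^p,\qquad q=gB^p-\pd_s\phi-\tfrac12|v|^2,\qquad \mathsf D=\pd_s+v\cdot\nabla+\tfrac12\dv v.
\]
Then $\psi=e^{i\phi}(B+\zeta)$ solves \eqref{eq:psi} if and only if
\begin{equation}\label{eq:zeta}
\LL\zeta+\NN(\zeta)+e_0=0,\qquad \LL\zeta:=i\mathsf D\zeta+\tfrac12\Delta\zeta+q\zeta+G\zeta_1 .
\end{equation}
Here $e_0=(i\mathsf D+\frac12\Delta+q)B$ is the residual of the profile, and
\[
\NN(\zeta)=g\big(|B+\zeta|^p(B+\zeta)-B^{p+1}-B^p\zeta-pB^p\zeta_1\big).
\]
The operator $\LL$ is symmetric for $\langle\cdot,\cdot\rangle$. Where $B>0$, the quadratic part of $\NN$ is
\[
\QQ(\zeta)=\frac G{2B}\big((p+1)\zeta_1^2+\zeta_2^2+2i\zeta_1\zeta_2\big).
\]
The local strength of the nonlinearity and the acoustic scale are
\[
\sn(s,y)=p\,s^{\al-1}|W(y)|^p,\qquad \sigma(s,y)=(s\,\sn(s,y))^{1/2}.
\]

\begin{lem}[Coefficients]\label{lem:coef}
Let $\pd$ be any product of the operators $s\pd_s$ and $\nabla$. For small $s$,
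\[
|\pd\log(B/|W|)|\lsm s^{\al-\epsilon},\qquad|\pd v|\lsm s^{-\epsilon}(1+\sn),\qquad|\pd q|\lsm s^{-\epsilon},\qquad\|e_0\|_{H^1}\lsm s^{2M}.
\]
Also $|\nabla^n|W|^p|\lsm|W|^{p-\epsilon}$.
\end{lem}

\begin{proof}
Derivatives of $\Psi$ of positive order are $O(|W|^{-\epsilon})$. This gives the last claim. On the support of $\chi_\mu$ they are $O(s^{-\epsilon})$, so the first two bounds follow from the form of the coefficients.

Where $\chi_\mu=1$, the recursion gives $|\pd(e_0/B)|\lsm s^{\al\mu-3}$. We also have $q=-\Delta B/(2B)+\re e_0/B$. This proves the remaining bounds there.

In case (b), consider the set $\{|W|\le2s^\mu\}$. The terms containing $|W|^p$ are bounded by a high power of $s$, and the other corrections carry positive integer powers of $s$. So each term in the definition of $q$ is $O(s^{-\epsilon})$ with its derivatives. On this set $|e_0|+|\nabla e_0|\lsm s^{-C}|W|^{1-\epsilon}$. Since $W$ is integrable to a power less than two, the $L^2$ norm of this function over the set is $O(s^{c\mu-C})$, with $c>0$ independent of $\mu$.
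\end{proof}

\begin{lem}[Nonlinear estimates]\label{lem:nonlin}
Let $\varpi=\frac12\min(1,p)$. Then
\begin{equation}\label{eq:N1}
|\NN(\zeta)|+|\nabla\NN(\zeta)|\lsm s^{-2}(|\zeta|^\varpi+|\zeta|^p)(|\zeta|+|\nabla\zeta|).
\end{equation}
Suppose that $B\gtrsim s^{1/p}$ and $|w|\le B/2$, and that $|w'|\le1$ if $p>1$. Then
\begin{equation}\label{eq:N2}
|\NN(w+w')-\QQ(w)|\lsm s^{-C}(|w|^3+|w||w'|+|w'|^2).
\end{equation}
\end{lem}

\begin{proof}
The function $\NN/g$ is homogeneous of degree $1+p$ in $(B,\zeta)$, and $|\nabla B|\lsm B^{1-\epsilon}$. For \eqref{eq:N1}, use Taylor's formula where $|\zeta|\le B/2$, and estimate each term separately elsewhere. For \eqref{eq:N2}, use Taylor's formula where $|w'|\le B/4$. Elsewhere both terms on the left are $O(g|w'|^{1+p})=O(s^{-C}|w'|^2)$.
\end{proof}

\section{Estimates for the adjoint equation}

Let $\vp\in C_c^\infty((0,s_0)\times\R^d)$, extended by zero to $s\ge s_0$. Put
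\[
\tp=\beta(s^{1-\al/8}D)\vp,\qquad\vp^\natural=(1+\sn)\tp_1+i\tp_2,\qquad D=-i\nabla .
\]
We call $\vp$ \emph{normalized} if
\begin{equation}\label{eq:normalized}
\|s^M\vp^\natural\|_{L^2L^2}^2+\|s^{M'}\LL\vp\|_{L^2H^{-1}}^2\le1 .
\end{equation}
Such a function may be as large as $\tau^{-M}$ at time $\tau$. We call a quantity \emph{negligible} if it is $O(\tau^{-M'-C})$.

\begin{prop}[Localization of test functions]\label{prop:test}
Let $\vp$ be normalized, $0<\tau<s_0$ and $I=[\tau,s_0]$. The following quantities are negligible.
\begin{enumerate}
\item[(i)] $\|\vp-\tp\|_{L^2(I;H^{-1})}$ and $\|\LL\tp\|_{L^2(I;H^4)}$.
\item[(ii)] $\|\nabla^n\tp\|_{L^2(I\times\{\sn(\tau,\cdot)\le1\})}$ for $n\le4$.
\item[(iii)] $\big\|\mathbf 1_{|D|\ge\xi_1}\big(\beta((y-y_0)/\rho)\,\tp\big)\big\|_{L^2(I;H^4)}$, where $|W(y_0)|^p\ge\tau^2$,
\[
\rho=\tau^{\al/200},\qquad \xi_1=\tau^{-\nu}/\sigma(\tau,y_0).
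\]
\end{enumerate}
Consequently, if $y_0$ is as in \textup{(iii)} and $F$ is supported in $I\times\{|y-y_0|\le\rho\}$, then
\begin{equation}\label{eq:osc}
|\langle F,\vp\rangle|\lsm\tau^{-M'-C}\|F\|_{L^2H^1}+\tau^{-M}\|\mathbf 1_{|D|\le\xi_1}F\|_{L^2L^2}.
\end{equation}
\end{prop}

\subsection{Two energy identities}
Define
\[
\sK=\tfrac12\|\nabla\zeta\|_{L^2}^2,\qquad \sP=\int G\zeta_1^2\,dy,\qquad \sE(\zeta)=\sK+\sP+\|\zeta\|_{L^2}^2 .
\]

\begin{lem}
If $\mathsf D\zeta=i(\frac12\Delta\zeta+G\zeta_1)+F$, then
\begin{align}
\frac d{ds}\big[s(\sK-\sP)\big]&=\sK+(1-\al)\sP+O\big(s^{\al/2}\sE(\zeta)+s\,\sE(\zeta)^{1/2}\sE(F)^{1/2}\big),\label{eq:lyap}\\
\frac d{ds}\int\zeta_1\zeta_2\,dy&\ge\sP-\sK+\int(F_1\zeta_2+F_2\zeta_1)\,dy.\label{eq:virial}
\end{align}
\end{lem}

\begin{proof}
The term $i(\frac12\Delta\zeta+G\zeta_1)$ is the Hamiltonian vector field of $\sK-\sP$, so it does not change this quantity. The transport terms contribute $O(s^{\al-1-\epsilon}\|\zeta\|_{H^1}^2)$ to $\sK'$. Together with the time dependence of $G$, they contribute $\int(\pd_sG+v\cdot\nabla G)\zeta_1^2$ to $\sP'$. By Lemma \ref{lem:coef},
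\begin{equation}\label{eq:Gs}
s(\pd_sG+v\cdot\nabla G)=(\al-2)G+O(s^{\al/2}(1+G)).
\end{equation}
This gives \eqref{eq:lyap}. In the derivative of $\int\zeta_1\zeta_2$ the transport terms cancel. What remains, apart from $F$, is $\frac12\|\nabla\zeta_2\|^2-\frac12\|\nabla\zeta_1\|^2+\sP\ge\sP-\sK$.
\end{proof}

Suppose that $\zeta$ vanishes for $s\ge s_0$ and has frequencies $|\xi|\ge1$. Let $\eta(s)$ be nondecreasing and zero near $s=0$. Then \eqref{eq:lyap} gives
\begin{equation}\label{eq:lyapint}
c\int\eta\,\sE(\zeta)\,ds\le\int s\eta'(\sP-\sK)\,ds+O\Big(\int\eta\,s^2\sE(F)\,ds\Big).
\end{equation}

\subsection{Proof of Proposition \ref{prop:test}}
We use two standard facts. Let a Fourier multiplier be smooth at scale $\xi_*$ and a function be smooth at scale $\rho_*$, where $\xi_*\rho_*$ exceeds a positive power of $1/\tau$. Then their commutator gains the factor $(\xi_*\rho_*)^{-1}$. Moreover, a composition of such operators is $O(\tau^\infty)$ if two of the factors have supports separated at the corresponding scale.

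We also use a finite sequence $\tau=\tau_0>\tau_1>\dots>\tau/2$ and nondecreasing cutoffs $\eta_j$ which pass from $0$ to $1$ on $[\tau_{j+1},\tau_j]$. In each step we first multiply the function by $\beta(s/\tau^{1/4})$. The part removed and the new source term are $O(\tau^{-M/4-C})$ times the weighted norm of the function. So we may assume $s\le2\tau^{1/4}$.

\emph{Step 1: very high frequencies.} Let $X=\|s^M\vp\|_{L^2H^{-1}}<\infty$ and $\xi_0=\tau^{-1+\al/4}$. Take real even high-pass multipliers $\Pi_j$ at frequency comparable to $\xi_0$, with $\Pi_{j+1}=1$ near the support of $\Pi_j$. Put $\zeta^j=\Pi_j\langle D\rangle^{-2}\vp$.

Since $G\lsm\tau^{\al-2}\ll\xi_0^2$, we have $\sP\le\sK$ for $\zeta^j$. The first term on the right of \eqref{eq:lyapint} can therefore be dropped. The source $F$ consists of $\Pi_j\langle D\rangle^{-2}\LL\vp$, the term with $q$, and the commutators with $G$ and with the transport terms. After multiplication by $s$, the last three are bounded in $H^1$ by
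\[
\big(s^{1-\epsilon}+s^{\al-1}\xi_0^{-1}+s^{\al-\epsilon}\big)\|\zeta^{j+1}\|_{H^1}+O(\tau^\infty)\|\vp\|_{H^{-1}}.
\]
Up to $O(\tau^\infty)$, $F$ has frequencies $\gtrsim\xi_0$, so its $H^1$ norm controls $\sE(F)^{1/2}$. Hence
\[
\|\zeta^j\|_{L^2(s\ge\tau_j;H^1)}\lsm\tau^{\al/8}\|\zeta^{j+1}\|_{L^2(s\ge\tau_{j+1};H^1)}+\tau^{-M'}(1+X).
\]
Iteration gives $\|\Pi_0\vp\|_{L^2(I;H^{-1})}\lsm\tau^{-M'}(1+X)$. Summing over dyadic $\tau$ and using \eqref{eq:normalized}, we obtain $X\lsm1+s_0^{M-M'}(1+X)$. Thus $X\lsm1$, and the part of $\vp$ with frequencies $\ge s^{-1+\al/6}$ is negligible in $L^2(I;H^{-1})$.

The commutator $[\LL,\beta(s^{1-\al/8}D)]$ is $O(s^{-C})$ from $H^{-1}$ to $H^4$, and it is $O(s^\infty)$ on frequencies $\le s^{-1+\al/6}$. This proves (i).

\emph{Step 2: the linear region.} Take nested cutoffs $\chi_j$, functions of $\sn(\tau,y)$, which equal one where $\sn(\tau,y)\le2$ and vanish where $\sn(\tau,y)\ge3$. Their derivatives are $O(\tau^{-\epsilon})$. On their supports, $\int_\tau^{s_0}\sup_yG\,ds\lsm1$. Since $\tp$ is band-limited,
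\[
\|[\LL,\chi_j]\tp\|_{L^2}\lsm\tau^{-\epsilon}s^{-1+\al/8}\|\chi_{j+1}\tp\|_{L^2}+O(\tau^\infty)\|\tp\|_{L^2}.
\]
The $L^2$ energy estimate and Gronwall's inequality give
\[
\|\chi_j\tp\|_{L^\infty(I;L^2)}\lsm\tau^{\al/40}\|\chi_{j+1}\tp\|_{L^\infty(I;L^2)}+\tau^{-M'-C}.
\]
They also show that the left side is $O(\tau^{-M-C})$ for each $j$. Iteration proves (ii) for $n=0$. Each derivative costs at most $\tau^{-1}$.

\emph{Step 3: the acoustic scale.} Now let $\chi_j$ be nested cutoffs to balls of radius comparable to $\rho$ around $y_0$. Let $\Pi_j$ be nested high-pass multipliers at frequency comparable to $\xi_1\gtrsim\tau^{-\al/2}$. Put $\zeta^j=\Pi_j\chi_j\tp$.

On these balls $G\approx G_0(s):=G(s,y_0)$. Outside a larger ball we replace $G$ by $G_0$, using a cutoff at scale $\rho$. This does not change $\LL(\chi_j\tp)$, and it preserves \eqref{eq:Gs}. Now $G\approx G_0$ everywhere.

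For $s\approx\tau$ we have $\xi_1G_0^{1/2}\approx\tau^{-1-\nu}$. Therefore
\[
\Big|\int\zeta^j_1\zeta^j_2\Big|\lsm\tau^{1+\nu}\sE(\zeta^j),\qquad
\Big|\int(F_1\zeta^j_2+F_2\zeta^j_1)\Big|\lsm\tau^{1+\nu}\sE(\zeta^j)^{1/2}\sE(F)^{1/2}.
\]
Insert \eqref{eq:virial} in \eqref{eq:lyapint} and integrate by parts in time. This yields
\begin{equation}\label{eq:cacc}
\int_{\tau_j}^{s_0}\sE(\zeta^j)\,ds\lsm\tau^\nu\int_{\tau_{j+1}}^{s_0}\sE(\zeta^j)\,ds+\int_{\tau_{j+1}}^{s_0}s^2\sE(F)\,ds .
\end{equation}
The contribution of $\LL\tp$ to $F$ is negligible by (i). In the other terms we may replace $\tp$ by $\zeta^{j+1}$, up to $O(\tau^\infty)$. They are bounded as follows.
\begin{itemize}
\item The commutator of $\Delta$ and $\chi_j$ has $s^2\sE\lsm s^{\al/4}\rho^{-2}\sE(\zeta^{j+1})$, because $\tp$ is band-limited.
\item The commutator of $G$ and $\Pi_j$ acts on the first component and takes values in the second. Its norm from $L^2$ to $H^1$ is $O(G_0/\rho)$. So it has $s^2\sE\lsm s^2G_0\rho^{-2}\sE(\zeta^{j+1})$.
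\item The transport commutator has order zero, has size $s^{\al-1-\epsilon}/\rho$, and preserves the components. It and the term with $q$ have $s^2\sE\lsm s^{\al-\epsilon}\rho^{-2}\sE(\zeta^{j+1})$.
\end{itemize}
All these factors are $O(\tau^{\al/20})$. Also $\sE(\zeta^j)\lsm\sE(\zeta^{j+1})$, up to $O(\tau^\infty)$. Iterating \eqref{eq:cacc}, we find that $\zeta^0$ is negligible in $L^2(I;H^1)$, and hence in $L^2(I;H^4)$. This proves (iii). Finally, \eqref{eq:osc} follows from (i), (iii) and \eqref{eq:normalized}. \qed

\section{Absorbed waves and quadratic control}\label{sec:waves}

This section takes place in rescaled variables, again called $(s,y)$, on the set $\frac13\le s\le3R$, $|y|_\infty\le3\ell$. The scales are those of \eqref{eq:scales}, and $h$ is a parameter with $\tau^2\le h\le\tau^{4\nu}$.

We write $f=\OO(a)$ if $f$ is $O(a)$ together with as many derivatives $s\pd_s$, $\ell\nabla_y$ and $\nabla_k$ as needed. Here $k$ is the wave vector introduced below. We assume that
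\begin{equation}\label{eq:slow}
G-g,\quad v,\quad q,\quad \mathsf b-1\quad\text{are real and }\OO(\ep),
\end{equation}
and we study $\C^2$-valued solutions of the real system
\begin{equation}\label{eq:sys}
h\mathsf Dz_1=-h^2(\tfrac12\Delta+q)z_2,\qquad h\mathsf Dz_2=Gz_1+h^2(\tfrac12\Delta+q)z_1 .
\end{equation}
Fix a real $\chi(y)=\OO(1)$ which equals one for $|y|_\infty\le\ell$ and is supported in $|y|_\infty<2\ell$.

\subsection{Construction of the waves}
Let $k_0=(\sqrt2,0,\dots,0)$. For $k$ near $k_0$ put
\[
A=\tfrac12|k|^2,\qquad V(s)=A(A-g(s)).
\]
If $G=g$ and $v=q=0$, then \eqref{eq:sys} has the solutions $e^{ik\cdot y/h}\mathbf Z(s)$, where
\[
\mathbf Z=(Z,Y),\qquad Y=hZ'/A,\qquad h^2Z''+VZ=0 .
\]
The function $V$ has one zero $s_*$. It is simple and close to $1$, and $V<0$ to its left.

We use the standard turning point theorem \cite[Chapter 11]{Olver}. Let $\varkappa$ be the smooth increasing solution of $\varkappa(\varkappa')^2=V$. There is a real solution $Z$ which, on compact intervals, is uniformly approximated together with $hZ'$ by
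\[
h^{-1/6}(\varkappa')^{-1/2}\operatorname{Ai}(-h^{-2/3}\varkappa),
\]
with an error $O(h)$ relative to the Airy envelope. For $k=k_0+h\xi$ with $|\xi|\le1$, we denote the corresponding vector by $\mathbf Z_\xi=(Z_\xi,Y_\xi)$. It follows that
\begin{gather}
|\mathbf Z_\xi(s)|\lsm\Gamma(s):=1+(|s-1|+h^{2/3})^{-1/4},\qquad \mathbf Z_\xi=O(h^\infty)\ \text{ on }[\tfrac14,\tfrac45],\label{eq:airy1}\\
\int_2^3Z_0^2\,ds\gtrsim1,\qquad\lim_{h,\xi\to0}\|\mathbf Z_\xi-\mathbf Z_0\|_{L^2(1/2,T)}=0\quad\text{for each }T.\label{eq:airy2}
\end{gather}
The bound for large $s$ holds because $(VZ^2+h^2Z'^2)'=V'Z^2$. Note that $\|\Gamma^2\|_{L^2(1/3,3R)}\lsm R$.

\begin{lem}[Absorbed waves]\label{lem:wave}
For $k$ near $k_0$ there are real functions $\theta=k\cdot y+\OO(R\ep)$ and $\vs=s+\OO(R\ep)$, and a matrix $\mathsf M=\OO(R/\ell)$ vanishing for $y\notin\operatorname{supp}\chi$, such that
\begin{equation}\label{eq:wave}
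z=e^{i\theta/h}(\chi I+\mathsf M)\,\mathbf Z(\vs)
\end{equation}
solves \eqref{eq:sys} up to an error $O(\tau^\infty)$ in $C^1$.
\end{lem}

\begin{proof}
We compute with expressions $m=m^0+m^1\omega$, where $m^0,m^1$ are functions of $(s,y)$ and $\omega^2=V(\vs)$. Set
\[
[m]=m^0Z(\vs)-ih\,m^1Z'(\vs),\qquad \pd m=\pd m^0+\omega\,\pd m^1 .
\]
The equation for $Z$ gives, for every first derivative $\pd$,
\[
-ih\,\pd\big(e^{i\theta/h}[m]\big)=e^{i\theta/h}\big[(\pd\theta+\omega\,\pd\vs)m-ih\,\pd m\big].
\]
Let $P=\nabla\theta+\omega\nabla\vs$, $\mathsf A=\frac12P\cdot P$ and $\Omega=\theta_s+\omega\vs_s+v\cdot P$.

\emph{Step 1: the phases.} We solve $\Omega^2=\mathsf A(\mathsf A-G)$. With $\theta=k\cdot y+\theta^1$ and $\vs=s+\vs^1$, this equation reads
\[
(2V\vs^1_s+V'\vs^1)+2\theta^1_s\,\omega=\mathcal R(\theta^1,\vs^1).
\]
Every term of $\mathcal R$ is at least quadratic, or contains a $y$-derivative of $(\theta^1,\vs^1)$, or has a factor $v$ or $G-g$. The equation $2Vb'+V'b=f$ has the solution
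\begin{equation}\label{eq:transport}
b(s)=\frac{\operatorname{sgn}V(s)}{2|V(s)|^{1/2}}\int_{s_*}^s\frac{f(s')}{|V(s')|^{1/2}}\,ds' .
\end{equation}
It is smooth at $s_*$, as one sees by substituting $s'=s_*+t(s-s_*)$. This formula, and ordinary integration from $s_*$, map $\OO(1)$ to $\OO(R)$ and $s^{-2}\OO(1)$ to $\OO(1)$. Successive approximation therefore starts with $(\theta^1,\vs^1)=\OO(R\ep)$, and each step reduces the error by a factor $O(R/\ell)$. We stop when the error is $\OO(\tau^\infty)$.

\emph{Step 2: the amplitudes.} Put $z_j=e^{i\theta/h}[m_j]$. On amplitudes, $h\mathsf D$ and $-h^2(\frac12\Delta+q)$ act as
\[
\widehat{\mathsf D}=i\Omega+h\pd_s+hE_1,\qquad\widehat{\mathsf A}=\mathsf A+hE_2 .
\]
Here and below $E_j$ is a differential operator mapping $\OO(1)$ to $\OO(1/\ell)$. The first equation is solved by $m_2=\widehat{\mathsf A}^{-1}\widehat{\mathsf D}m_1$, with a finite Neumann series for the inverse. The second becomes
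\[
(\widehat{\mathsf D}\widehat{\mathsf A}^{-1}\widehat{\mathsf D}+\widehat{\mathsf A}-G)m_1=0 .
\]
Its term of order $h^0$ is $\OO(\tau^\infty)$ by Step 1. After multiplication by $A/h$, the rest is $(\mathcal T+h\pd_s^2+E_3)m_1$, where
\[
\mathcal T(m^0+m^1\omega)=i(2Vm^1_s+V'm^1)+2i\,m^0_s\,\omega .
\]
We iterate $m_1=\chi-\mathcal T^{-1}(h\pd_s^2+E_3)m_1$, using \eqref{eq:transport}. The first correction is $\OO(R/\ell)$. Since $\pd_s^2\OO(1)=s^{-2}\OO(1)$, each further step gains $O(h+R/\ell)$. The support in $y$ is preserved. Finally $m_2=i\omega\chi/A+\OO(R/\ell)$, which gives \eqref{eq:wave}.
\end{proof}

Let $z_\xi$ be the wave with $k=k_0+h\xi$, multiplied by a time cutoff which is supported in $[\frac12,2R]$ and equals one on $[\frac34,R]$. By \eqref{eq:airy1}, the lower cutoff and all boundary terms at $s=\frac12$ produce errors $O(\tau^\infty)$. We omit them from the formulas.

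\subsection{Observability of the slow modes}
Let $R_0=\min(R,\,8h^{-1/(1-\al)})$. For $\Phi=(\vr,\vt)\in H^1([\frac12,R_0];\C^2)$ define
\[
T_\xi\Phi=\int_{1/2}^{R_0}g\Big[\vr\big((p+1)Z_0Z_\xi+Y_0Y_\xi\big)+h^{-1}\vt\,(Z_0Y_\xi+Y_0Z_\xi)\Big]ds .
\]

\begin{lem}[Observability]\label{lem:obs}
There is $\xi_*>0$ with the following property. Let $|\xi|\le\xi_*$ and $a=|\xi|^2/2$. If $\Phi(R_0)=0$ and
\begin{equation}\label{eq:slowode}
\vr'=a\vt+e_1,\qquad\vt'=(g-h^2a)\vr+e_2,
\end{equation}
then $\|\Phi\|_{L^2}\lsm R^C(|T_\xi\Phi|+\|e\|_{L^2})$.
\end{lem}

\begin{proof}
Let $\eta>0$ be a small constant, and define $r$ by $ar^\al=\eta$. By the definition of $R_0$ we have $h^2a\lsm as^\al g(s)$. On $[\frac12,\min(r,R_0)]$, the terms containing $a$ are therefore a perturbation of size $O(\eta)$ of the integral equations, in the norm $\sup(|\vr|+s^{1-\al}|\vt|)$. If $r\ge R_0$, this gives $\|\Phi\|_{L^2}\lsm R^C\|e\|_{L^2}$ at once.

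Suppose that $r<R_0$, so that $a\gtrsim R^{-1}$. In the rest of the proof we suppress terms of size $R^C\|e\|_{L^2}$. We have
\[
\frac d{ds}\Big(s\big[(g-h^2a)|\vr|^2-a|\vt|^2\big]\Big)=-\big((1-\al)g+h^2a\big)|\vr|^2-a|\vt|^2 .
\]
Integrating over $[r,R_0]$ and writing $\vr_*=\vr(r)$, we get
\begin{equation}\label{eq:odetail}
ra|\vt(r)|^2+\int_r^{R_0}\big(g|\vr|^2+a|\vt|^2\big)ds\lsm r^{\al-1}|\vr_*|^2 .
\end{equation}
In particular $|\vt(r)|\lsm\eta^{-1/2}r^{\al-1}|\vr_*|$. Let $\vt_0=-s^{\al-1}/(1-\al)$. Solving \eqref{eq:slowode} from $s=r$, we find on $[\frac12,r]$ that
\begin{equation}\label{eq:odehead}
\begin{gathered}
\vr=\vr_*(1+O(\eta^{1/2})),\qquad\vt'=g\vr_*(1+O(\eta^{1/2})),\\
\vt=\vr_*\big(\vt_0+O(\eta^{1/2}+\eta^{-1/2}r^{\al-1})\big).
\end{gathered}
\end{equation}
It remains to bound $|\vr_*|$ by $|T_\xi\Phi|$.

Since $A=1+O(h|\xi|)$, we have $h^{-1}(Z_0Y_\xi+Y_0Z_\xi)=(Z_0Z_\xi)'+O(|\xi|\Gamma^2)$. Hence
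\[
T_\xi\Phi=\int\Big[g\vr\big((p+1)Z_0Z_\xi+Y_0Y_\xi\big)-(g\vt)'Z_0Z_\xi+O(|\xi|\,g|\vt|\,\Gamma^2)\Big]ds .
\]
By \eqref{eq:odetail} and Cauchy-Schwarz, the interval $[r,R_0]$ contributes $O_\eta(r^{\al-1})|\vr_*|$. Choose first $\eta$ small, and then $\xi_*$ small, so that $r$ is large. By \eqref{eq:odehead}, \eqref{eq:airy1} and \eqref{eq:airy2}, $T_\xi\Phi$ differs by an arbitrarily small multiple of $|\vr_*|$ from
\[
\vr_*\int_{1/2}^\infty\Big[g\big((p+1)Z_0^2+Y_0^2\big)-(g\vt_0)'Z_0^2\Big]ds .
\]
Now $(Z_0^2+Y_0^2)'=g(Z_0^2)'$ and $\vt_0'=g$. Two integrations by parts give
\[
-\int(g\vt_0)'Z_0^2=\int\vt_0(Z_0^2+Y_0^2)'=-\int g(Z_0^2+Y_0^2).
\]
So the coefficient of $\vr_*$ equals $p\int gZ_0^2\,ds$. This is bounded below by \eqref{eq:airy2}.
\end{proof}

\subsection{The local control}
For $\Phi=(\vr,\vt)(s,y)$ and $\C^2$-valued $z,z'$, define the bilinear form
\[
\PP(z,z')=\iint\mathsf b\,G\Big[\vr\big((p+1)z_1z_1'+z_2z_2'\big)+h^{-1}\vt\,(z_1z_2'+z_2z_1')\Big]ds\,dy .
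\]
For $\xi\in\frac\pi{2\ell}\mathbb Z^d$ put $\Phi_\xi=\int\chi^2\Phi\,e^{i\xi\cdot y}dy$. Let $\Xi$ be the finite set of such $\xi$ with $|\xi|\le\xi_*$.

\begin{prop}[Local quadratic control]\label{prop:local}
Let $\mathbf f\in L^2$ be $\R^2$-valued and supported in $I_0\times\{|y|_\infty\le\ell\}$, where $I_0\subset[1,R_0]$. There are numbers $c_\xi$, $\xi\in\Xi$, linear in $\mathbf f$, with $\ell^{d/2}|c|\lsm R^C\|\mathbf f\|_{L^2}$, such that the following holds. Here $|c|$ is the Euclidean norm.

Given $m_0>0$, set $m=\ell^{d/2}|c|+m_0$ and
\begin{equation}\label{eq:U}
U=\ep^{-1/4}m^{1/2}z_0+\ep^{1/4}m^{-1/2}\sum_{\xi\in\Xi}c_\xi z_\xi .
\end{equation}
Let $\Phi$ be real, vanish for $s\ge R_0$, and satisfy, for $|y|_\infty\le2\ell$,
\begin{gather}
\vr_s=-\tfrac12\Delta\vt+e_1,\qquad\vt_s=(g+\tfrac12h^2\Delta)\vr+e_2,\label{eq:Phi}\\
\sum_{n\le4}\|\nabla^n\Phi\|_{L^2}+\ep^{-1}\sum_{n\le2}\|\nabla^ne\|_{L^2}\lsm R\YY,\qquad\sum_{\xi\notin\Xi}\|\Phi_\xi\|_{L^2(I_0)}^2\lsm\YY^2,\label{eq:Y}
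\end{gather}
for some number $\YY$. Then
\begin{equation}\label{eq:local}
\Big|\tfrac12\PP(\overline U,U)-\iint\mathbf f\cdot\Phi\Big|\lsm\ell^{-1/2}(\|\mathbf f\|_{L^2}+m_0)\,\YY .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the coefficients.} Expand $\mathbf f=\sum\mathbf f_\xi(s)e^{i\xi\cdot y}$ on $|y|_\infty\le2\ell$. Then $\iint\mathbf f\cdot\Phi=\sum\int\mathbf f_\xi\cdot\Phi_\xi\,ds$. By Lemma \ref{lem:obs} and the Riesz representation theorem, for $\xi\in\Xi$ there is $c_\xi$, linear in $\mathbf f_\xi$, such that $|c_\xi|\lsm R^C\|\mathbf f_\xi\|_{L^2}$ and
\[
\Big|\int\mathbf f_\xi\cdot\Phi_\xi\,ds-c_\xi T_\xi\Phi_\xi\Big|\lsm R^C\|\mathbf f_\xi\|_{L^2}\|e_\xi\|_{L^2}.
\]
Here $e_\xi$ is the error of $\Phi_\xi$ in \eqref{eq:slowode}. It comes from $e$ and from $[\Delta,\chi^2]$. So Parseval's identity gives $\sum\|e_\xi\|^2\lsm\ell^d(R\YY/\ell)^2$ and $\sum\|\mathbf f_\xi\|^2\lsm\ell^{-d}\|\mathbf f\|^2$. Using the last bound in \eqref{eq:Y} for $\xi\notin\Xi$, we obtain
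\begin{equation}\label{eq:step1}
\Big|\iint\mathbf f\cdot\Phi-\sum_{\Xi}c_\xi T_\xi\Phi_\xi\Big|\lsm\ell^{-1/2}\|\mathbf f\|_{L^2}\YY .
\end{equation}

\emph{Step 2: comparison with constant coefficients.} Two solutions of \eqref{eq:sys} satisfy the local mass identity
\[
h^{-1}G(z_1z_2'+z_2z_1')=\pd_s(z\cdot z')+\dv\big(v\,z\cdot z'+j\big),
\]
where $j=\frac h2(z_1\nabla z_2'-z_2'\nabla z_1+z_1'\nabla z_2-z_2\nabla z_1')$. For our waves we therefore have, up to $O(\tau^\infty)\YY$,
\begin{equation}\label{eq:current}
\PP(z,z')=\iint\Big[\mathsf bG\vr\big((p+1)z_1z_1'+z_2z_2'\big)-z\cdot z'\,(\pd_s+v\cdot\nabla)(\mathsf b\vt)-j\cdot\nabla(\mathsf b\vt)\Big].
\end{equation}
This expression contains no negative power of $h$. In particular,
\begin{equation}\label{eq:crude}
|\PP(\overline{z_\xi},z_{\xi'})|\lsm\ell^C\YY .
\end{equation}

Take $(z,z')=(\overline{z_0},z_\xi)$. Each of the following changes in \eqref{eq:current} costs $O(\ell^C\ep\YY)$.
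\begin{itemize}
\item Replace $\mathsf b,G,v$ by $1,g,0$.
\item The bounds on $k$-derivatives in Lemma \ref{lem:wave} give $\theta_\xi-\theta_0=h(\xi\cdot y+O(R\ep))$ and $\vs_\xi-\vs_0=O(hR\ep)$. Since $|h\mathbf Z_\xi'|\lsm|\mathbf Z_\xi|$, we may replace the exponential factor by $e^{i\xi\cdot y}$, and $\mathbf Z_\xi(\vs_\xi)$ by $\mathbf Z_\xi(\vs_0)$.
\item Use $\vs_0$ as the time variable, and replace $s$ by $\vs_0$ in the remaining factors. The shift is $O(R\ep)$. By \eqref{eq:Phi} and \eqref{eq:Y}, the time derivatives of $\vr$, $\nabla\vt$ and $\vt_s-e_2$ are $O(R\YY)$ in $L^2$, while $e_2$ is $O(R\ep\YY)$.
\end{itemize}
After these changes, the terms coming from $\chi I$ in \eqref{eq:wave} give $T_\xi\Phi_\xi$, by the mass identity with constant coefficients. Thus
\begin{equation}\label{eq:compare}
\PP(\overline{z_0},z_\xi)=T_\xi\Phi_\xi+\iint e^{i\xi\cdot y}\,r_\xi\cdot(\vr,\vt_s,\nabla\vt)+O(\ell^C\ep\YY).
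\end{equation}
Here $r_\xi$ is supported in $|y|_\infty\le2\ell$, and $|\nabla^nr_\xi|\lsm R^C\ell^{-1-n}\Gamma(s)^2$. Integration by parts and Schur's test give
\[
\Big\|\sum_\Xi c_\xi e^{i\xi\cdot y}r_\xi\Big\|_{L^2}\lsm R^C\ell^{-1}\ell^{d/2}|c| .
\]
Since $\sum|c_\xi|\lsm m$, it follows that
\begin{equation}\label{eq:step2}
\sum_\Xi c_\xi\PP(\overline{z_0},z_\xi)=\sum_\Xi c_\xi T_\xi\Phi_\xi+O(R^C\ell^{-1}m\YY).
\end{equation}

\emph{Step 3: the self-interaction of $z_0$.} Take $\xi=0$ in \eqref{eq:compare}, with the main term kept in the form \eqref{eq:current}. Substitute \eqref{eq:Phi} for $\vt_s$ and integrate by parts in $y$. This gives
\[
\PP(\overline{z_0},z_0)=\iint F\cdot\Phi+O(\ell^C\ep\YY),\qquad\|\nabla^nF\|_{L^2}\lsm\ell^{C-n},
\]
with $F$ supported in $|y|_\infty\le2\ell$. Solve $-\pd_sX_2=F_2$ and $-\pd_sX_1=gX_2+F_1$, with $X=0$ at $s=\frac13$. By \eqref{eq:Phi},
\[
\iint F\cdot\Phi=\iint X\cdot e+\tfrac12\iint\big(h^2\Delta X_2\,\vr-\Delta X_1\,\vt\big).
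\]
The first term is $O(\ell^C\ep\YY)$. The second has the original form, with $F$ smaller by a factor $O(R^2\ell^{-2})$. After finitely many repetitions we get
\begin{equation}\label{eq:step3}
|\PP(\overline{z_0},z_0)|\lsm\ell^C\ep\YY .
\end{equation}

Finally, expand $\frac12\PP(\overline U,U)$. The cross terms give $\re\sum c_\xi\PP(\overline{z_0},z_\xi)$. By \eqref{eq:step3} and \eqref{eq:crude}, the other terms are $O(\ep^{1/2}\ell^Cm\YY)$. Now \eqref{eq:local} follows from \eqref{eq:step1} and \eqref{eq:step2}.
\end{proof}

\section{The global control}

We return to the original variables. Define
\[
\|F\|_{\ZZ}=\|s^{-M'}F\|_{L^2((0,s_0);H^1)}+\sup\{|\langle F,\vp\rangle|:\vp\text{ normalized}\}.
\]
For $f\in L^2((0,s_0)\times\R^d)$ let
\[
\BB f=s^M\beta(s^{1-\al/8}D)\big((1+\sn)f_1+if_2\big),
\]
so that $\langle\BB f,\vp\rangle=\langle f,s^M\vp^\natural\rangle$. Throughout this section $\|f\|_{L^2}\le1$. We construct a sum of waves whose quadratic term imitates $\BB f$.

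\subsection{Cells and frequencies}
Fix a dyadic $\tau\le s_0/2$. Near the set $\{\sn(\tau,\cdot)>1\}$ we have $|\nabla\log|W||\lsm\tau^{-\epsilon}$. So $|W|$ changes only by a factor $1+o(1)$ over distances $O(\ell\tau^{\al/2})$.

Take a maximal family of disjoint cubes centered at points $y_Q$ of this set, with half-sides $\frac1{10}\ell\,\sigma(\tau^{1+\delta},y_Q)$. Their dilates by a factor $50$ each meet a bounded number of others. We may therefore choose $\tau_Q=c_Q\tau^{1+\delta}$, with $c_Q$ in a fixed finite subset of $[1,\frac32]$, so that $c_Q\ne c_{Q'}$ whenever two different dilates meet. Put
\[
\sigma_Q=\sigma(\tau_Q,y_Q),\qquad h_Q=1/\sn(\tau_Q,y_Q),\qquad K_Q=k_0/(h_Q\sigma_Q).
\]
By maximality, $\{\sn(\tau,\cdot)>1\}$ can be partitioned into measurable \emph{cells}
\[
Q\subset\{|y-y_Q|_\infty\le\ell\sigma_Q\}.
\]
The cubes $Q^*=\{|y-y_Q|_\infty\le3\ell\sigma_Q\}$ have bounded overlap. Since $W\in L^2$, there are at most $\tau^{-C_1}$ cells of generation $\tau$, with $C_1=C_1(d,p)$. Since $W\not\equiv0$, there is at least one.

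We have $|K_Q|^2=2p\,\tau_Q^{\al-2}|W(y_Q)|^p$. Hence, for distinct cells of any generations,
\begin{equation}\label{eq:sep}
|K_Q\pm K_{Q'}|\gtrsim|K_Q|+|K_{Q'}|\qquad\text{if }Q^*\cap Q'^*\ne\emptyset .
\end{equation}

Rescale time by $\tau_Q$, and rescale space by $\sigma_Q$ around $y_Q$. With $h=h_Q$, the equation $\LL\zeta=0$ becomes \eqref{eq:sys}, with the coefficients
\[
g\,(B/|W(y_Q)|)^p,\qquad h\sigma_Qv,\qquad\sigma_Q^2q
\]
in place of $G,v,q$. Let $\mathsf b=|W(y_Q)|/B$. Lemma \ref{lem:coef} gives \eqref{eq:slow}. Since $\sn(\tau,y_Q)>1$, we have $\tau^2\le h\le\tau^{4\nu}$.

Let $\mathbf f$ be the function $s^M(h(1+\sn)f_1,f_2)$, restricted to $[\tau,2\tau]\times Q$ and written in the rescaled variables. Its time support $I_0$ lies in $[1,R_0/2]$. Let $U$ be given by \eqref{eq:U} with $m_0=\tau^{M+C_1}$. Define
\[
w_Q=(2\tau_Q|W(y_Q)|)^{1/2}\,(\re U_1+i\re U_2).
\]
This function is supported in $[\tau_Q/2,2R\tau_Q]\times Q^*$. It depends continuously on finitely many bounded linear functionals of $f$. By \eqref{eq:wave},
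\begin{equation}\label{eq:wQ}
w_Q=\sum_\pm e^{\pm iK_Q\cdot y}A_\pm,\qquad|\nabla^nA_\pm|\lsm\tau^{M/2-C}(\tau^\nu|K_Q|)^n .
\end{equation}
So the spectrum of $w_Q$ lies within $\tau^{\nu/2}|K_Q|$ of $\pm K_Q$, up to $O(\tau^\infty)$. Moreover,
\begin{equation}\label{eq:above}
|K_Q|\,\sigma(s,y_Q)\gtrsim h^{-1}\ge\tau^{-4\nu}\gg s^{-\nu}\qquad\text{for }s\ge\tau_Q/2 .
\end{equation}
Thus frequencies of size $\gtrsim|K_Q|$ lie above the threshold in \eqref{eq:osc}.

\subsection{Summation of the waves}
Fix arbitrary signs $\iota_Q=\pm1$ for the cells of all generations, and put $w=w[f]=\sum\iota_Qw_Q$. The sum is locally finite in time.

\begin{prop}[Global quadratic control]\label{prop:global}
Uniformly in $f$ and in the signs,
\begin{equation}\label{eq:wsize}
\|w(s)\|_{H^1\cap W^{1,\infty}}\lsm s^{M/2-C},
\end{equation}
and $\|\LL w+\QQ(w)-\BB f\|_{\ZZ}\to0$ as $s_0\to0$.
\end{prop}

\begin{proof}
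Only the generations with $s^2\le\tau\lsm s^{1/(1+\delta)}$ are present at time $s$. Since $\delta M\le1$, \eqref{eq:wQ} gives \eqref{eq:wsize}. So $\QQ(w)$ and $\BB f$ are $O(s^{M-C})$ in $L^2([s,2s];H^1)$, which is sufficient for the first part of the norm.

Let $\vp$ be normalized. We bound the contribution of generation $\tau$ to each remaining quantity by a positive power of $\tau$. The proposition then follows by summation over dyadic $\tau\le s_0/2$.

\emph{Step 1: the linear term.} Up to $O(\tau^\infty)$, $\LL w_Q$ comes from the cutoff on $[R\tau_Q,2R\tau_Q]$, and it has the form \eqref{eq:wQ}. Here $R\tau_Q\ge\tau^{1-\kappa/2}$. Apply \eqref{eq:osc} at time $R\tau_Q$, using \eqref{eq:above}. This gives
\[
\|\LL w_Q\|_{\ZZ}\lsm\tau^{M/2-C}\,\tau^{-(1-\kappa/2)M'}\le\tau^{\kappa M/8-C}.
\]

\emph{Step 2: oscillating quadratic terms.} Let $Q\ne Q'$ have generations $\tau\le\tau'$, and suppose that the supports of their waves meet. Then $\tau'\le\tau^{1/2}$. Their cross term in $\QQ(w)$ is supported in $s\ge s_1:=\max(\tau_Q,\tau_{Q'})/2$. It has size $\tau^{M/2-C}\tau'^{M/2}$. By \eqref{eq:sep}, its spectrum lies in $|\xi|\gtrsim|K_Q|$, up to $O(\tau^\infty)$. By \eqref{eq:osc} at time $s_1$, its pairing with $\vp$ is $O(\tau^{M-M'-C})$. There are at most $\tau^{-C}$ such pairs.

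The same argument applies to the terms of $\QQ(w_Q)$ of the types $UU$ and $\overline U\,\overline U$. Let $\QQ_Q$ be the remaining part of $\QQ(w_Q)$, of the type $\overline UU$. It does not depend on $\iota_Q$.

\emph{Step 3: the main term.} Call a quantity \emph{small} if it is $O(\tau^{-M+\kappa M/2})$. In the variables of the cell $Q$, consider $(\tp_1/h,\tp_2)$. For $s\ge R_0/2$ it is small on $Q^*$, together with four spatial derivatives. If $R_0=R$, this follows from \eqref{eq:normalized}. If $R_0<R$, then $\sn\le1$ there, and Proposition \ref{prop:test}(ii) applies.

Let $\Phi$ be this vector multiplied by a time cutoff which passes from one to zero on $[R_0/2,R_0]$. Put
\[
\YY=\|\Phi\|_{L^2(s\ge1/3,\ |y|_\infty\le3\ell)}+\tau^{-M+\kappa M/4}.
\]
We check the hypotheses of Proposition \ref{prop:local}.
\begin{itemize}
\item Apply Proposition \ref{prop:test}(iii) at time $\tau_Q/3$. On the cube, $\Phi$ agrees up to a small error with a function of rescaled frequency $O(\tau^{-2\nu})$. Bernstein's inequality, localized by the rapid decay of its kernel, gives $\|\nabla^n\Phi\|_{L^2(|y|_\infty\le2\ell)}\lsm R\YY$ for $n\le4$.
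\item By Proposition \ref{prop:test}(i), \eqref{eq:Phi} holds with $e$ equal to a small term plus $\OO(\ep)\Phi+\OO(\ep)\nabla\Phi$.
\item Apply Proposition \ref{prop:test}(iii) at time $\tau$. On $I_0$ the rescaled frequency is $O(\tau^{\al\delta/2-\nu})=o(1)$, up to a small error. This gives the last bound in \eqref{eq:Y}.
\end{itemize}

Let $\mathsf j=\tau_Q\sigma_Q^d$ be the Jacobian of the rescaling. By the normalization of $w_Q$, and by Proposition \ref{prop:test}(i),
\[
\langle\QQ_Q,\vp\rangle=\tfrac12\,\mathsf j\,\PP(\overline U,U)+O(\tau^{\kappa M/2-C}),\qquad
\langle\mathbf 1_{[\tau,2\tau]\times Q}f,s^M\vp^\natural\rangle=\mathsf j\iint\mathbf f\cdot\Phi .
\]
We have $|\mathbf f|\lsm\tau^M|f|$. We also have $|\Phi|\lsm R|\vp^\natural|$, because $h^{-1}\lsm R\,\sn$ on the support of $\Phi$. By \eqref{eq:local}, the difference of the two pairings is bounded by a constant times
\[
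\ell^{-1/2}R\,\tau^M\big(\|f\|_{L^2([\tau,2\tau]\times Q)}+\tau^{C_1}\big)\|\vp^\natural\|_{L^2([\tau_Q/3,s_0]\times Q^*)}+\tau^{\kappa M/4-C}.
\]
Sum over the cells of generation $\tau$, using Cauchy-Schwarz, bounded overlap and \eqref{eq:normalized}. The result is $O(\ell^{-1/2}R\,\tau^{-\delta M})=O(\ell^{-1/4})$.

Finally, the part of $f$ on $[\tau,2\tau]\times\{\sn(\tau,\cdot)\le1\}$ contributes $O(\tau^{M-M'-C})$, by Proposition \ref{prop:test}(ii).
\end{proof}

\section{Proof of the main theorem}

\subsection{The fixed point}
Let $\mathcal H$ be the real Hilbert space of pairs $(f,w')$ on $(0,s_0)\times\R^d$, with
\[
\|(f,w')\|_{\mathcal H}^2=\|f\|_{L^2L^2}^2+\|s^{-M'}w'\|_{L^2H^1}^2 .
\]
Let $\|F\|_\ZZ<\infty$. Since $\LL$ is symmetric, \eqref{eq:normalized} and the Riesz representation theorem give a solution of
\[
\LL w'+\BB f=F,\qquad\|(f,w')\|_{\mathcal H}\le\|F\|_\ZZ .
\]
Let $\mathcal GF$ be the solution of least norm. It lies in the closed span of the elements of $\mathcal H$ which represent the test functions. So if $F_n\to F$ in distributions and $\|F_n\|_\ZZ$ is bounded, then $\mathcal GF_n\rightharpoonup\mathcal GF$.

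Consider the convex, weakly compact set
\[
\mathcal K=\big\{(f,w'):\ \|(f,w')\|_{\mathcal H}\le1,\ \|s^{-M'}\LL w'\|_{L^2H^1}\le1\big\}.
\]
For $(f,w')\in\mathcal K$ let $w=w[f]$, and put
\[
F(f,w')=-e_0-\big(\LL w+\QQ(w)-\BB f\big)-H,\qquad H=\NN(w+w')-\QQ(w).
\]
If $(f,w')$ is a fixed point of $\mathcal GF$, then $\zeta=w+w'$ solves \eqref{eq:zeta}.

We estimate $H$ on a dyadic interval $I=[\tau,2\tau]$. The function $e^{i\phi}w'$ solves the free Schr\"odinger equation with a source of size $\tau^{M'-C}$ in $L^2(I;H^1)$. By the Strichartz estimates \cite{Caz},
\begin{equation}\label{eq:str}
\|w'\|_{C(I;H^1)}+\|w'\|_{L^{2+4/d}(I;W^{1,2+4/d})}\lsm\tau^{M'-C}.
\end{equation}
Since $2+2p<2+4/d$, the bounds \eqref{eq:N1}, \eqref{eq:wsize} and \eqref{eq:str} give
\begin{equation}\label{eq:H1}
\|H\|_{L^2(I;H^1)}\lsm\tau^{(1+\varpi)M/2-C}.
\end{equation}
We take $\kappa<\varpi$. Then \eqref{eq:H1} is smaller than $\tau^{M'+C}$ by a positive power of $\tau$. This controls the first part of $\|H\|_\ZZ$. By Proposition \ref{prop:test}, it also controls the pairing of $H$ with $\vp-\tp$, and with $\tp$ on $\{\sn(\tau,\cdot)\le1\}$.

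On the complementary set we use \eqref{eq:N2}. If $p>1$, then $d=1$, and \eqref{eq:str} gives the required bound $|w'|\le1$. Thus $H$ is $O(\tau^{M/2+M'-C})$ in $L^\infty(I;L^1)$ on this set. Bernstein's inequality gives $\|\tp\|_{L^2(I;L^\infty)}\lsm\tau^{-M-C}$. So the pairing is $O(\tau^{\kappa M/8-C})$.

It follows that $\|H\|_\ZZ\to0$ as $s_0\to0$. The same holds for $e_0$, by Lemma \ref{lem:coef}. With Proposition \ref{prop:global}, we may fix $s_0$ so that $\|F(f,w')\|_\ZZ\le\frac12$ and $\|s^{-M'}\BB f\|_{L^2H^1}\le\frac12$ on $\mathcal K$. Then $\mathcal GF$ maps $\mathcal K$ into itself.

Suppose that $(f_n,w'_n)\rightharpoonup(f,w')$ in $\mathcal K$. Each $w_Q[f_n]$ converges strongly. By the Aubin-Lions lemma, $w'_n\to w'$ in $L^2_{\rm loc}$. In view of \eqref{eq:str}, $F(f_n,w'_n)\to F(f,w')$ in distributions. So $\mathcal GF$ is continuous on $\mathcal K$ for the weak topology, which is metrizable there. The Schauder-Tychonoff theorem gives a fixed point.

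\subsection{Construction and convergence}
For this fixed point, $\psi=e^{i\phi}(B+w+w')$ solves \eqref{eq:psi}. It is continuous in $H^1$ and belongs to the Strichartz spaces locally in time. By \eqref{eq:wsize} and \eqref{eq:str},
\[
\|\psi(s)-Be^{i\phi}\|_{H^1}\lsm s^{M/2-C}.
\]
We choose $M$ with $M/2-C\ge N$. The corresponding $u$ solves \eqref{eq:nls} for $t>1/s_0$ and satisfies \eqref{eq:main}. Since $p<4/d$, it extends uniquely to a global $L^2$ solution \cite{Tsu}, and the property $Ju\in C(\R;L^2)$ persists \cite{Caz}.

Let $\al>\frac12$. Where $\chi_\mu=1$, the exponent in $a^{(\mu)}$ equals $it^{1-\al}|W|^p/(1-\al)+O(t^{1-2\al+\epsilon})$. The mass of $W$ on the remaining set tends to zero. This proves \eqref{eq:ode}.

\subsection{Non-uniqueness}
The construction works for every choice of the signs, with the same $s_0$. We show that the signs can be read off from $\zeta=w+w'$.

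Let $Q$ be a cell of generation $\tau$. Let $Y_Q$ be the function which, in the variables of $Q$, equals $\mathbf 1_{[2,3]}(s)\re z_0$, the real part being taken componentwise. It depends neither on $f$ nor on the signs.

In \eqref{eq:U}, the second term is smaller than the first by a factor $O(\ep^{1/2})$, and $m\ge\tau^{M+C_1}$. By \eqref{eq:airy2},
\[
\langle w_Q,Y_Q\rangle\gtrsim\tau^{M/2+C}.
\]
By \eqref{eq:sep} and \eqref{eq:wQ}, all the other waves together contribute $O(\tau^\infty)$ to $\langle w,Y_Q\rangle$. Finally $|\langle w',Y_Q\rangle|\lsm\tau^{M'-C}$, and $M'-M/2=\kappa M/8\gg C$. Therefore
\[
\iota_Q=\operatorname{sgn}\langle\zeta,Y_Q\rangle .
\]
Different choices of signs thus give different solutions. There are infinitely many cells, so we obtain a continuum of solutions. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
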